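\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bU}{\mathbf U}
\newcommand{\bP}{\mathbf P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bv}{\mathbf v}
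\newcommand{\be}{\mathbf e}
\newcommand{\app}{\mathrm{app}}

\title{Justification of the ray theory for curved solitary gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify the classical ray theory of solitary waves from the three-dimensional gravity water waves system. According to this theory, a slowly curved crest moves along its normal at the speed of the local solitary wave, and the energy contained in a ray tube is conserved. Given a smooth solution of these equations with closed crests, we construct exact solutions of finite energy which follow it, with an error $O(\delta)$, for times of order $1/\delta$. Here $1/\delta$ is the length scale of the crest and of the bottom. No symmetry is assumed, and the amplitude is independent of $\delta$. The result holds for all Froude numbers below a fixed constant larger than one, and more generally wherever the line solitary waves are transversely spectrally stable. The main step is a polynomial bound for the flow linearized about the curved wave.
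\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the propagation of solitary waves with curved crests in a layer of inviscid, incompressible and irrotational fluid. There is no surface tension, and gravity is normalized to one. The fluid occupies
\[
\Omega_t=\{(X,z)\in\R^2\times\R:\ -h(\delta X)<z<\zeta(t,X)\},
\]
where $\delta>0$ is small, $h\in C_b^\infty(\R^2)$ and $\inf h>0$. The depth $h$ may be constant. The elevation $\zeta$ and the velocity potential $\Phi$ solve $\cE(\zeta,\Phi)=0$, where
\begin{equation}\label{euler}
\begin{aligned}
\cE_1&=\Delta_{X,z}\Phi, &
\cE_2&=\big(\p_z\Phi+\delta\na h(\delta X)\cdot\na_X\Phi\big)\big|_{z=-h},\\
\cE_3&=\p_t\zeta-\big(\p_z\Phi-\na\zeta\cdot\na_X\Phi\big)\big|_{z=\zeta},\quad &
\cE_4&=\zeta+\big(\p_t\Phi+\tfrac12|\na_{X,z}\Phi|^2\big)\big|_{z=\zeta}.
\end{aligned}
\end{equation}
With $\psi=\Phi|_{z=\zeta}$, $U=(\zeta,\psi)$ and the Dirichlet--Neumann operator $G[\zeta]$, the system reads
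\begin{equation}\label{ww}
\cW(U):=\Big(\p_t\zeta-G[\zeta]\psi,\ \ \p_t\psi+\zeta+\frac12|\na\psi|^2-\frac{(G[\zeta]\psi+\na\zeta\cdot\na\psi)^2}{2(1+|\na\zeta|^2)}\Big)=0 .
\end{equation}
It is locally well posed \cite{Wu,Lannes}. Small localized data over a flat bottom give global solutions \cite{Wang}, and general data give a lifespan of the order of the inverse of the amplitude \cite{ASL,FM}. The waves studied here have a fixed amplitude and an energy of order $1/\delta$, so these results only apply on bounded time intervals.

A solitary wave in nature has neither a straight crest nor a flat bed. Boussinesq \cite{Boussinesq} predicted the effect of a slow change of depth by assuming that the wave keeps its energy. In two horizontal dimensions, this idea became the ray theory of Grimshaw \cite{Grimshaw}, Kulikovskii and Reutov \cite{KR}, Ostrovsky and Shrira \cite{OS} and Miles \cite{Miles77}, which is analogous to Whitham's shock dynamics \cite{Whitham}. Each piece of the crest moves along its normal at the speed of the local solitary wave, and the energy between two neighbouring rays is constant. Since the speed depends on the amplitude, the rays cannot be computed beforehand, and one obtains a quasilinear hyperbolic equation. Such equations remain a standard tool; see \cite{WH} for recent work on the KP equation. All these derivations are formal.

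Let us recall the closest rigorous results. The KdV and KP approximations \cite{Craig,SW,LS,ASL} describe nearly straight waves, in a limit where the amplitude tends to zero as the time of propagation grows. The cylindrical KdV equation was justified from a radial Boussinesq model in \cite{HPS}. The motion of a soliton in a slowly varying medium has been analysed for one-dimensional models: equations of KdV type \cite{DS,Holmer,Munoz} and, recently, Boussinesq systems \cite{dLGMMP}. Curved fronts have been treated for the kinks of semilinear wave equations \cite{Jerrard,dPJM}. The last two groups of works rely on the coercivity of an energy. For gravity solitary waves, the energy--momentum functional is strongly indefinite, and the known stability results are linear and concern straight crests. They are due to Pego and Sun \cite{PS} for plane perturbations and to Rousset and Sun \cite{RS} for three-dimensional ones.

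In this paper we prove that the ray theory describes exact solutions of \eqref{ww}, on times during which the amplitude, the direction of propagation and the depth all change by relative amounts of order one. To our knowledge this was open, even over a flat bottom.

\subsection{The line solitary waves}
For a given $U$, let $(V,B)$ be the horizontal and vertical velocities at the surface, and let $\fa=1+\p_tB+V\cdot\na B$. By \cite{Lannes}, the equation $d\cW(U)\dot U=F$ is equivalent to
\begin{equation}\label{lin}
P_Uv:=\big(\p_tv_1+\dv(Vv_1)-G[\zeta]v_2,\ \ \p_tv_2+V\cdot\na v_2+\fa v_1\big)=(F_1,F_2-BF_1),
\end{equation}
where $v=(\dot\zeta,\dot\psi-B\dot\zeta)$. This does not require $U$ to be a solution.

Over a constant depth $h$, a line solitary wave of speed $c>\sqrt h$ and direction $\bn$ is a solution $(\zeta_{c,h}(\xi),\Phi_{c,h}(\xi,z))$, $\xi=X\cdot\bn-ct$, with $\zeta_{c,h}$ even. We normalize $\Phi_{c,h}\to0$ as $\xi\to+\infty$. The energy per unit length of crest is
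\[
E(c,h)=\frac12\int\zeta_{c,h}^2\,d\xi+\frac12\iint|\na\Phi_{c,h}|^2\,dz\,d\xi .
\]
In the moving frame and at transverse frequency $\eta\in\R$, the operator \eqref{lin} is $\p_t-L(\eta)$, with
\[
L(\eta)=\begin{pmatrix}\p_\xi((c-V)\,\cdot)&G_\eta[\zeta_{c,h}]\\-\fa&(c-V)\p_\xi\end{pmatrix}
\qquad\text{on }\ \mathcal Y_a=e^{-a\xi}\big(L^2(\R)\times H^{1/2}(\R)\big).
\]
It depends analytically on $\eta^2$. If $V<c$, it is elliptic of order one in $\xi$, since the off-diagonal entries have order $1/2$ in this scale of spaces.

\begin{defn}\label{def-stable}
An open interval $I\subset(1,\infty)$ is \emph{stable} if there is a smooth family of solitary waves, defined for $c/\sqrt h\in I$, with the following properties, locally uniformly in $(c,h)$. The functions $\zeta_{c,h}$, $\na\Phi_{c,h}$ and all their derivatives in $(\xi,z,c,h)$ decay exponentially. One has $V<c$, $\fa>0$ and $\p_cE>0$. Finally, for every small $a>0$:
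\begin{itemize}
\item[(S1)] $\lambda-L(\eta)$ is invertible on $\mathcal Y_a$ whenever $\Re\lambda\ge0$ and $(\lambda,\eta)\ne(0,0)$;
\item[(S2)] $0$ is an isolated eigenvalue of $L(0)$ with a single Jordan block, of size two. It splits into eigenvalues $\pm i\lambda_1\eta-\lambda_2\eta^2+O(\eta^3)$ of $L(\eta)$, where $\lambda_1,\lambda_2>0$.
\end{itemize}
\end{defn}

The next statement is a reformulation of the results of \cite{PS,RS}; see Appendix \ref{app}.

\begin{prop}\label{prop-small}
There is $\mathsf F_0>1$ such that the interval $(1,\mathsf F_0)$ is stable.
\end{prop}

\subsection{The ray equation and the main result}
Let $Y=\delta X$ and $S=\delta t$, and let $\tau(Y)$ be the slow time at which the crest reaches $Y$. The ray theory is the equation
\begin{equation}\label{ray}
\dv\big(E(c,h)\,\bn\big)=0,\qquad c=\frac1{|\na\tau|},\qquad \bn=\frac{\na\tau}{|\na\tau|}.
\end{equation}
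Its linearization is
\begin{equation}\label{raylin}
\dot\tau\mapsto\dv\Big(\big(cE\,\bn^\perp\otimes\bn^\perp-c^2\p_cE\,\bn\otimes\bn\big)\na\dot\tau\Big).
\end{equation}
Since $\p_cE>0$, this operator is strictly hyperbolic and $\tau$ is a time function for it. Hence any smooth simple closed curve, together with any smooth speed on it such that $c/\sqrt h\in I$, determines a local solution.

By a \emph{regular front} on $[0,T]$ we mean a smooth solution of \eqref{ray} on a compact annulus $\cO\subset\R^2$ such that $c/\sqrt h\in I$, the crests $\Gamma_S=\{\tau=S\}$ are simple closed curves which foliate $\cO$, and $\tau(\cO)$ is a neighbourhood of $[0,T]$. The position relative to the crest is measured by
\begin{equation}\label{defx}
x=\tau(\delta X)/\delta-t .
\end{equation}

\begin{thm}\label{thm}
Let $I$ be a stable interval, for instance $I=(1,\mathsf F_0)$, and let $\tau$ be a regular front on $[0,T]$. There exist $\tau_1\in C^\infty(\cO)$, vanishing on $\Gamma_0$, and for each small $\delta$ a function $U^\app\in C_c^\infty([0,T/\delta]\times\R^2)$, with the following properties.

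\emph{(1)} Uniformly for $0\le t\le T/\delta$ and $X\in\R^2$,
\begin{equation}\label{leading}
\zeta^\app(t,X)=\zeta_{c,h}\big(c\,(x+\tau_1)\big)+O(\delta).
\end{equation}
Here $c,h,\tau_1$ are evaluated at $\delta X$, and the first term is replaced by $0$ if $\delta X\notin\cO$. The corresponding formula holds for the velocity field.

\emph{(2)} For all integers $k\ge10$ and $N\ge1$, there are $s_*,M_*,\delta_*>0$ such that, if $\delta<\delta_*$ and $U_{\rm in}\in H^\infty(\R^2)$ satisfies $\|U_{\rm in}-U^\app(0)\|_{H^{s_*}}\le\delta^{M_*}$, then the solution of \eqref{ww} with data $U_{\rm in}$ exists on $[0,T/\delta]$ and
\[
\sup_{0\le t\le T/\delta}\|U(t)-U^\app(t)\|_{H^k(\R^2)}\le\delta^N .
\]
In particular, these exact solutions satisfy \eqref{leading}.
\end{thm}

\begin{rmk}
The function $U^\app$ has a complete expansion in $\delta$. Behind the crest, its first term is a shelf of height $O(\delta)$ which solves the linear shallow water equations, as the formal theory predicts \cite{Miles79}.
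\end{rmk}

\begin{rmk}
For an outgoing circular crest over a flat bottom, \eqref{ray} says that $|Y|E(c,h)$ is constant. If the wave starts in $(1,\mathsf F_0)$ it stays there, so $T$ is arbitrary. For small waves $E$ behaves like the power $3/2$ of the amplitude. The amplitude thus follows the law $|Y|^{-2/3}$, instead of the law $|Y|^{-1/2}$ of linear geometrical optics.
\end{rmk}

\begin{rmk}
The data in Theorem \ref{thm} are prepared, and we say nothing about times at which the solution of \eqref{ray} is no longer smooth. We prove stability only for $(1,\mathsf F_0)$. Some restriction on the amplitude is expected: the computations of \cite{KT} indicate that $\lambda_2$ changes sign at a height of about $0.71h$.
\end{rmk}

\subsection{Outline of the proof and main difficulties}
As in the theory of viscous shocks and boundary layers \cite{GX,GR,GMWZ}, we first construct an approximate solution by matched expansions, and then study the linearized equation by freezing coefficients. The residual is $O(\delta^\infty)$, whereas the energy method only bounds the linearized flow by $e^{C/\delta}$. Our main task is to replace this bound by a power of $1/\delta$. Three regimes have to be distinguished.

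$\bullet$ \textbf{High frequencies.} The system is quasilinear, so freezing coefficients loses derivatives. However, short waves are carried by the fluid particles, which cross the wave in a bounded time. A weight that increases across the crest therefore controls high norms by a low one.

$\bullet$ \textbf{Away from the crest.} The wave is faster than all linear waves. This is the reason for the exponential weights of \cite{PW,PS}. We use a truncated weight of this kind, adapted to the curved crest, and we estimate the energy flux directly in the fluid.

$\bullet$ \textbf{Near the crest.} We argue by duality and construct approximate solutions of the backward problem. Freezing coefficients works except on the two modes in (S2). These obey a damped wave equation along the crest, as Mizumachi found for the KP-II equation \cite{Miz}. The displacement of the crest may be $\delta^{-2}$ times larger than the source, so an error $O(\delta)$ on this mode is too large. We reduce it to $O(\delta^2)$ by using the time derivative of the approximate solution.

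We conclude by a Nash--Moser iteration \cite{Moser,Lannes}. As in \cite{TZ}, the accuracy of $U^\app$ compensates for the large constants.

\medskip
\textbf{Organization of the paper.} Section \ref{sec-app} constructs $U^\app$. Section \ref{sec-energy} treats the first two regimes, and Section \ref{sec-crest} the third. Theorem \ref{thm} is proved in Section \ref{sec-proof}, and Proposition \ref{prop-small} in the appendix.

\section{Construction of the approximate solution}\label{sec-app}

We flatten the domain by $z=\zeta+(h+\zeta)\rho$, $-1\le\rho\le0$, and write $\bU=(\zeta,\Phi)$. Let $\chi_1$ be a cutoff supported in the interior of $\cO$ and equal to one near $\{0\le\tau\le T\}$. We compose $\tau$ with a function of slope in $[0,1]$, so that it is unchanged near $\operatorname{supp}\chi_1$ and locally constant near $\p\cO$. It then extends to $\R^2$, with
\begin{equation}\label{beta}
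\beta:=\sup_{\R^2}\sqrt h\,|\na\tau|<1 .
\end{equation}
Thus \eqref{defx} is defined everywhere. We shrink $\cO$ to an annulus containing $\operatorname{supp}\chi_1$ on which $\tau$ is unchanged.

Fix a small $d>0$, less than the decay rate in $x$ of all the solitary waves involved. Let $\cS$ be the space of smooth functions of $(x,\rho)$ such that, for every $d'<d$ and with all derivatives, the function is $O(e^{-d'x})$ as $x\to+\infty$ and equals a polynomial in $x$ up to $O(e^{d'x})$ as $x\to-\infty$. We call this polynomial the \emph{polynomial part}. Taking it commutes with products and derivatives.

\begin{prop}\label{prop-app}
There is $\bU^\app$, defined for $0\le t\le T/\delta$, supported in $|X|\le C/\delta$ and bounded in $C_b^\infty$ uniformly in $\delta$, such that the following hold with all derivatives in $(t,X,\rho)$.
\begin{itemize}
\item[(i)] $\cE(\bU^\app)=O(\delta^\infty)$.
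\item[(ii)] For $|x|\le\log^2\delta$, one has $\bU^\app\sim\sum_j\delta^j\bU_j(x,Y,\rho)$ with $\bU_j\in C^\infty(\cO;\cS)$. The term $\bU_0$ is the solitary wave at $\xi=c(x+\tau_1)$. The polynomial part of $\bU_1$ has the form $(\kappa(Y),\kappa(Y)x+\tilde\kappa(Y))$.
\item[(iii)] $\zeta^\app$ and the first derivatives of $\Phi^\app$ differ by $O(\delta)$ from $\chi_1$ times the corresponding quantities for this solitary wave.
\end{itemize}
\end{prop}

We set $U^\app=(\zeta^\app,\Phi^\app|_{\rho=0})$. Part (1) of Theorem \ref{thm} follows from (iii). By (i) and elliptic regularity, $\cW(U^\app)$ and its time derivatives are $O(\delta^\infty)$ in every $H^s$.

\subsection{The expansion near the crest}
For the moment, let $\tau$ be any phase which is $C^1$-close to the given one. On functions of $(x,Y,\rho)$, the derivatives at fixed $\rho$ are $\p_t=-\p_x$ and $\na_X=\na\tau\,\p_x+\delta\na_Y$. For $\delta=0$, the point $Y$ is a parameter, and the solitary wave $\bU_0$, taken at $\xi=cx$, solves $\cE=0$. Let $\cE'$ be the linearization at $\bU_0$ for $\delta=0$.

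For arbitrary $(\zeta,\Phi)$, put $e=\frac12\zeta^2+\frac12\int|\na_{X,z}\Phi|^2dz$ and $\mathbf j=-\int\Phi_t\na_X\Phi\,dz$, where the derivatives are at fixed $z$. An integration by parts gives
\begin{equation}\label{energy}
\p_te+\dv\mathbf j=\zeta_t\,\cE_4-\Phi_t|_{z=\zeta}\,\cE_3-\Phi_t|_{z=-h}\,\cE_2-\int\Phi_t\,\cE_1\,dz .
\end{equation}
Let $\ell(\bF)$ be the integral over $x\in\R$ of the right-hand side, with $(\zeta,\Phi)=\bU_0$ and with $\cE$ replaced by $\bF$.

\begin{lem}\label{lem-solv}
If $\bF\in\cS$ and $\ell(\bF)=0$, then $\cE'\dot\bU=\bF$ has a unique solution $\dot\bU\in\cS$ with $\int\dot\zeta\,\p_x\zeta_0\,dx=0$. It depends smoothly on $\bF$ and on $(\na\tau,h)$.
\end{lem}

\begin{proof}
Fix $a\in(0,d)$ and work first in $e^{-ax}H^\infty$. We pass to the variation of $\Phi$ at fixed $z$. We then remove $F_1,F_2$ by solving a mixed problem with zero Dirichlet data at the surface (see \eqref{ell} below). The equation becomes $L(0)v=f$. By (S2) and ellipticity, the kernel of $\cE'$ is spanned by $\p_x\bU_0$, and its range has codimension one. Linearizing \eqref{energy} and integrating in $x$ gives $\ell\circ\cE'=0$. The range is therefore $\ker\ell$, and the normalized solution is unique and smooth in the parameters.

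Let $\cE'_\flat$ be the linearization at rest, so that $\cE'_\flat\dot\bU=\bF+(\cE'_\flat-\cE')\dot\bU$. The last term is $O(e^{-(d-a)|x|})$. After a Fourier transform in $x$, the poles of $(\cE'_\flat)^{-1}$ are the zeros of
\[
k^2\cosh(hk/c)-(k/c)\sinh(hk/c).
\]
Since $c^2>h$, the only real zero is $k=0$. For small $d$ there is no other zero in $|\Im k|<d$, and the inverse grows at most polynomially in this strip. The transform of $\bF$ is meromorphic there, with its only pole at $0$. Shifting the contour gives the required behaviour at $\pm\infty$, with any rate less than $d-a$; the residue is the polynomial part. In particular $\dot\bU$ grows polynomially, and repeating the argument gives every rate $d'<d$. The same applies to derivatives in the parameters.
\end{proof}

Choose $\bF_*\in\cS$, smooth in the parameters, with $\ell(\bF_*)=1$. Lemma \ref{lem-solv} determines recursively $\bU_j\in\cS$ and scalars $\mathcal M_j[\tau]$ such that, as formal series,
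\[
\cE\Big(\sum_{j\ge0}\delta^j\bU_j\Big)=\sum_{j\ge1}\delta^j\mathcal M_j[\tau]\,\bF_* .
\]
Each $\mathcal M_j[\tau]$ is a smooth function of finitely many derivatives of $\tau$ and $h$. To compute $\mathcal M_1$, apply \eqref{energy} to $\bU_0$. At order $\delta^0$ we get $\mathbf j=ce\,\bn$, hence $\int\mathbf j\,dx=E\bn$. At order $\delta$ we integrate in $x$. The boundary terms are $O(\delta^2)$, so
\[
\mathcal M_1[\tau]=\dv(E\bn).
\]

We now use the formal phase $\tau+\delta\tau_1+\delta^2\tau_2+\cdots$, where $\tau$ is the given front. The equation $\sum\delta^j\mathcal M_j=0$ holds at order $\delta$ by \eqref{ray}. At order $\delta^{j+1}$, it prescribes the image of $\tau_j$ under \eqref{raylin} in terms of $\tau,\dots,\tau_{j-1}$. We solve these linear hyperbolic equations on $\cO$ with zero Cauchy data on $\Gamma_0$. Finally we expand in $\delta$ the resulting functions of $x+\tau_1+\delta\tau_2+\cdots$. This gives a formal solution of $\cE=0$ in the variable \eqref{defx}, still denoted by $\sum\delta^j\bU_j$, whose first term is the one in (ii).

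\subsection{The shelf -- proof of Proposition \ref{prop-app}}
The polynomial parts $\bar\bU_j=(\bar\zeta_j,\bar\Phi_j)$ also form a formal solution. Their degrees in $x$ satisfy
\begin{equation}\label{deg}
\deg\bar\Phi_j\le j,\qquad\deg\bar\zeta_j\le j-1,\qquad\deg\p_\rho\bar\Phi_j\le j-2 .
\end{equation}
This is clear for $j=0$. Suppose that it holds below order $j\ge1$. Give $\delta^ix^l$ the weight $i-l$, so that $\p_t$ and $\na_X$ raise weights by one. Terms of lower order then contribute weight at least two to $\cE_1,\cE_2,\cE_3$, and at least one to $\cE_4$. Consequently
\[
h^{-2}\p_\rho^2\bar\Phi_j+c^{-2}\p_x^2\bar\Phi_j,\qquad\p_\rho\bar\Phi_j|_{\rho=-1},\qquad\p_x\bar\zeta_j+h^{-1}\p_\rho\bar\Phi_j|_{\rho=0}
\]
have degree at most $j-2$, and $\bar\zeta_j-\p_x\bar\Phi_j|_{\rho=0}$ has degree at most $j-1$. Suppose that the leading term of $\bar\Phi_j$ is $bx^l$ with $l>j$. The first two relations show that $b$ is independent of $\rho$, and the last two give $l(l-1)(1-h/c^2)b=0$. This is impossible. Thus $\deg\bar\Phi_j\le j$, and the same relations give the rest of \eqref{deg}. For $j=1$, the equation $\cE_4=0$ gives $\bar\zeta_1=\p_x\bar\Phi_1$, as stated in (ii).

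By \eqref{deg}, $\sum\delta^j\bar\bU_j$ is a formal power series in $\delta$ and $\delta x=\tau(Y)-S$. We match it with an outer expansion $\sum\delta^j\bU^{(j)}(S,Y,\rho)$ such that $\zeta^{(0)}=0$. Put $\varphi_j=\Phi^{(j)}|_{\rho=0}$. The equations $\cE_1=\cE_2=\cE_4=0$ express $\Phi^{(j)}$ and $\zeta^{(j+1)}$ as differential polynomials in $\varphi_0,\dots,\varphi_j$. Then $\cE_3=0$ becomes the usual long wave hierarchy
\begin{equation}\label{outer}
\p_S^2\varphi_j-\dv(h\na\varphi_j)=\mathcal R_j(\varphi_0,\dots,\varphi_{j-1}),
\end{equation}
where $\mathcal R_j$ is a differential polynomial with no constant term.

By \eqref{beta}, the surface $\{S=\tau(Y)\}$ is spacelike for \eqref{outer}. We solve \eqref{outer} with the Cauchy data on this surface given by the above power series, multiplied by $\chi_1$. The solutions are smooth, and compactly supported in $Y$ for bounded $S$. The power series solves the same hierarchy, and the surface is not characteristic. Hence, in the interior of $\{\chi_1=1\}$, it is the Taylor series of the outer expansion on the surface.

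Let $\chi_-(x)$ be smooth, equal to $1$ for $x\le0$ and to $0$ for $x\ge1$. We define $\bU^\app$ as a Borel sum of
\[
\sum_j\delta^j\Big(\chi_1(Y)\big(\bU_j-\chi_-(x)\bar\bU_j\big)+\chi_-(x)\bU^{(j)}\Big),
\]
whose coefficients are uniformly bounded in $C_b^\infty$. Up to $O(\delta^\infty)$, it equals the inner series for $|x|\le\log^2\delta$, the outer series for $x\le-\log^2\delta$, and zero for $x\ge\log^2\delta$. This proves (i) and (ii). Since $\varphi_0-\chi_1\bar\Phi_0=O(\delta)$ on the support of $\chi_-'$, we also obtain (iii). \qed

\section{Weighted energy estimates for the linearized system}\label{sec-energy}

From now on $t\in[0,T/\delta]$, and
\[
\|u\|_s=\sum_{j\le2}\sup_t\|\p_t^ju\|_{H^s},\qquad [F]_s=\sum_{j\le1}\sup_t\|\p_t^jF\|_{H^s}.
\]
A norm without index is an $L^2$ norm at fixed time. We linearize about $U=U^\app+u$, where $u$ is small and $\|u\|_s<\infty$ for all $s$. In the strip $\R^2\times(-1,0)$, the harmonic extension $\phi$ of $v_2$ satisfies
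\[
\dv(Q\na\phi)=0,\qquad(Q\na\phi)_3|_{\rho=-1}=0,\qquad(Q\na\phi)_3|_{\rho=0}=Gv_2 ,
\]
where $G=G[\zeta]$ and $Q$ is a symmetric, uniformly positive matrix. We write $Q^0,G^0$ when $\zeta=0$.

The usual tame elliptic estimates \cite{Lannes} hold here uniformly in $\delta$. Indeed, the potential of $U$ differs from $\Phi^\app$ by the solution of an elliptic problem with boundary value $u_2$ and source $\dv((Q^\app-Q)\na\Phi^\app)+O(\delta^\infty)$, so only the $C_b^\infty$ bounds of $\bU^\app$ enter. Thus, for a fixed integer $r$ and for $\|u\|_r$ small,
\begin{equation}\label{tame}
\big[(Q,B,V,\fa,\cW)(U)-(Q,B,V,\fa,\cW)(U^\app)\big]_s\le C_s\|u\|_{s+r},
\end{equation}
and $G$, $d\cW$, $d^2\cW$ obey the corresponding tame bounds. We shall enlarge $r$ a finite number of times.

Fix a small $a\in(0,d/4)$. For a large parameter $\gamma$, set $\sigma=\gamma\delta$ and
\[
\omega=e^{-\sigma t}\,\frac{\delta^7+e^{ax}}{1+\delta^7e^{ax}},\qquad m=-\frac{\p_t\omega}\omega,\qquad m_0=\delta+\sech(2ax),\qquad R_\delta=\frac6a|\log\delta| .
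\]
Here $\p_t$ is taken at fixed $X$. We always choose $\delta$ small after $\gamma$, and constants in $\lesssim$ depend on neither. One checks that
\begin{equation}\label{weights}
m\approx\sigma+\min(1,\delta^{-7}e^{-a|x|}),\qquad\frac{m_0}m\lesssim\frac1\gamma+e^{-a|x|},\qquad|\na\omega|\le\frac\beta{\sqrt h}\,m\omega ,
\end{equation}
and that all derivatives of $\log\omega$, $\log m$, $\log m_0$ in $X$ are $O(a)$. By Proposition \ref{prop-app}, when $u=0$,
\begin{equation}\label{coef}
V,\quad\fa-1,\quad Q-Q^0,\quad\na_{t,X}Q\qquad\text{and all their derivatives are }O(m_0).
\end{equation}
Moreover, $\fa$ and $1-V\cdot\na\tau$ are bounded below by a positive constant.

We shall use a weighted elliptic estimate. Suppose that $\dv(Q\na\varphi+F)=F_0$, $\varphi|_{\rho=0}=0$ and $(Q\na\varphi+F)_3|_{\rho=-1}=0$. If $\varpi(X)>0$ and $|\na\varpi|\le Ca\varpi$, then, for $a$ small,
\begin{equation}\label{ell}
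\|\varpi\varphi\|+\|\varpi\na\varphi\|\lesssim\|\varpi F\|+\|\varpi F_0\| .
\end{equation}
To see this, test with $\varpi^2\varphi$ and use Poincar\'e's inequality in $\rho$. A horizontal divergence in $F_0$ can be included in $F$. Also, if a vector field $q$ satisfies $q_3|_{\rho=-1}=0$, then
\begin{equation}\label{trace}
\|\varpi q_3|_{\rho=0}\|^2\lesssim\|\varpi q\|\,\big(\|\varpi\na_Xq\|+\|\varpi\dv q\|\big).
\end{equation}

With $\p^\alpha=\p_X^\alpha$, define
\[
|v|_s^2=\sum_{|\alpha|\le s}\|\sqrt m\,\omega\,\p^\alpha v_1\|^2+\|\sqrt m\,\omega\,\p^\alpha\na\phi\|^2,\qquad\cN_s^2=\int_0^{T/\delta}|v|_s^2\,dt,
\]
and let $\cN_*$ be the space-time $L^2$ norm of $e^{ax-\sigma t}v_2$ on $\{|x|\le R_\delta\}$. In the next two statements, $v$ is the solution of $P_Uv=f$, $v(0)=0$, with $f$ smooth in $X$. It exists and is smooth in $X$ because $\fa>0$ \cite{Lannes}.

\begin{prop}\label{prop-high}
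For each $s\ge1$ there are $\gamma_s,M_s$ such that, if $\gamma\ge\gamma_s$ and $\|u\|_r\le\delta^{M_s}$, then
\[
\cN_s\lesssim\cN_0+\delta^{-C}\big(\|f\|_{L^2H^{s+1}}+\|u\|_{s+r}\,\cN_0\big).
\]
\end{prop}

\begin{prop}\label{prop-far}
Let $u=0$. There are $\gamma_0$ and a cutoff $\chi\in C_c^\infty(\R)$ such that, for every $k\ge0$ and $\gamma\ge\gamma_0$,
\[
\cN_3+\cN_*\le C_k\|e^{-\sigma t}\chi(x)v\|_{L^2H^{-k}}+\delta^{-C}\|f\|_{L^2H^4},
\]
where $C_k$ is independent of $\gamma$ and $\delta$.
\end{prop}

\subsection{Proof of Proposition \ref{prop-high}}
Assume first that $u=0$. For a large constant $K$, let
\[
\tilde\omega=\omega\exp\Big(K\int_{-\infty}^x\sech(2ax')\,dx'\Big),\qquad\tilde m=-(\p_t+V\cdot\na)\log\tilde\omega .
\]
Then $\omega\le\tilde\omega\le C_K\omega$, the derivatives of $\tilde\omega$ are $O_K(m\omega)$, and $|\tilde m|+|\na\tilde m|\le C_Km$. Since $1-V\cdot\na\tau$ is bounded below,
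\begin{equation}\label{damp}
\tilde m\ge c_0\big(m+K\sech(2ax)\big),
\end{equation}
with $c_0>0$ independent of $K$ and $\gamma$.

For $|\alpha|=s$, let $w=\tilde\omega\p^\alpha v$ and let $\phi_w$ be the harmonic extension of $w_2$. Put
\[
\varphi=\phi_w-\tilde\omega\p^\alpha\phi,\qquad q=Q\na\phi_w-\tilde\omega\p^\alpha(Q\na\phi).
\]
Then $\varphi|_{\rho=0}=0$, $q_3|_{\rho=-1}=0$, and
\[
q=Q\na\varphi+(\p^\alpha\phi)\,Q\na\tilde\omega-\tilde\omega[\p^\alpha,Q]\na\phi,\qquad\dv q=-\na\tilde\omega\cdot\p^\alpha(Q\na\phi).
\]
The field $q-Q\na\varphi$ involves at most $s-1$ horizontal derivatives of $\na\phi$, with coefficients $O_K(m\omega)$. The function $\dv q$ is a sum of such terms and of horizontal derivatives of such terms. We apply \eqref{ell} with $\varpi=m^{-1/2}$ to $\varphi$ and to $\na_X\varphi$, and then use \eqref{trace}. This gives
\begin{equation}\label{comm}
\begin{aligned}
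\|\sqrt m\,\phi_w\|+\|\sqrt m\,(\na\phi_w-\tilde\omega\p^\alpha\na\phi)\|&\le C_K|v|_{s-1},\\
\|m^{-1/2}q_3|_{\rho=0}\|&\le C_K|v|_{s-1}^{1/2}|v|_s^{1/2}.
\end{aligned}
\end{equation}
Since $q_3|_{\rho=0}=Gw_2-\tilde\omega\p^\alpha Gv_2$, the function $w$ solves
\begin{equation}\label{eqw}
P_Uw=-\tilde mw+\tilde\omega\p^\alpha f-(q_3|_{\rho=0},0)-\tilde\omega\big(\dv([\p^\alpha,V]v_1),\ [\p^\alpha,V]\cdot\na v_2+[\p^\alpha,\fa]v_1\big).
\end{equation}

Let $H=\frac12\int\fa w_1^2+\frac12\iint Q\na\phi_w\cdot\na\phi_w$. For any extension $\bar g$ to the strip of a function $g$, we have $\int gGw_2=\iint Q\na\phi_w\cdot\na\bar g$. We extend $V\cdot\na w_2$ by $V\cdot\na_X\phi_w$ and integrate by parts in $X$. With \eqref{coef}, we obtain
\[
\frac{dH}{dt}\le\int\big(\fa w_1(P_Uw)_1+(P_Uw)_2\,Gw_2\big)+C\big(\|\sqrt{m_0}\,w_1\|^2+\|\sqrt{m_0}\,\na\phi_w\|^2\big).
\]
We insert \eqref{eqw}. In its second component we extend $w_2$ by $\phi_w$, $v_2$ by $\phi$, and all other factors as functions independent of $\rho$. The term $-\tilde mw$ contributes
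\[
-\int\tilde m\,\fa w_1^2-\iint\tilde m\,Q\na\phi_w\cdot\na\phi_w+O_K(|v|_{s-1}|v|_s).
\]
The top order parts of the commutators are bounded \emph{pointwise} by
\[
Cm_0\,\tilde\omega\sum_{|\alpha'|=s}\big(|\p^{\alpha'}v_1|+|\p^{\alpha'}\na\phi|\big),
\]
with $C$ independent of $K$. We sum over $|\alpha|=s$. By \eqref{damp} and \eqref{comm}, all the top order terms carrying $m_0$ are absorbed when $K$ and $\gamma$ are large. With $K$ now fixed, we are left with
\[
\frac d{dt}\sum_{|\alpha|=s}H+c_1|v|_s^2\lesssim|v|_{s-1}^{1/2}|v|_s^{3/2}+\delta^{-C}\|f\|_{H^{s+1}}|v|_s .
\]
Since $|v|_{s-1}\le\varepsilon|v|_s+C_\varepsilon|v|_0$, an integration in time gives the result.

If $u\ne0$, we split each coefficient according to \eqref{tame}. The perturbation and its first two derivatives in $X$, as well as its time derivative, are $O(\delta)$, hence $O(m_0)$. The weights lie between two powers of $\delta$. By interpolation, the contributions of the perturbation to $q-Q\na\varphi$, to $\dv q$ and to the commutators are bounded, in the norms used above, by $\delta^{-C}(\|u\|_r|v|_s+\|u\|_{s+r}|v|_0)$. The first term is absorbed if $M_s$ is large. \qed

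\subsection{Proof of Proposition \ref{prop-far}}
We start with $\cN_*$. For $x'\ge-R_\delta$, the value of $e^{\sigma t}\sqrt m\,\omega$ at $x'$ is at least a constant times $\min(e^{ax'},\delta^{-13/2})$. For fixed $X$ and $|x|\le R_\delta$, we therefore have
\[
e^{ax-\sigma t}|v_2(t)|\lesssim\int_0^t\big(e^{-a(t-t')}+\delta^{13/2}e^{ax}\big)\,|\sqrt m\,\omega\,\p_tv_2|(t')\,dt' .
\]
The second kernel has bounded Hilbert--Schmidt norm, because $e^{aR_\delta}=\delta^{-6}$ and $t'\le T/\delta$. Using the equation for $v_2$ and the trace theorem, we get
\begin{equation}\label{hardy}
\cN_*\lesssim\cN_1+\delta^{-C}\|f\|_{L^2L^2}.
\end{equation}

Next we compare with still water, by writing
\[
\p_tv_1=G^0v_2+g_1,\qquad\p_tv_2=-v_1+g_2 .
\]
Let $\mathsf v=(v_1,\na v_2)$. We estimate $(G-G^0)v_2$ by applying \eqref{ell} and \eqref{trace} to the difference of the two harmonic extensions, and \eqref{ell} to $\phi-v_2$. With \eqref{coef}, this gives
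\begin{equation}\label{gest}
\big\|\omega m^{-1/2}(g_1,\na g_2)\big\|\lesssim\big\|\omega m^{-1/2}m_0\,(|\mathsf v|+|\na\mathsf v|)\big\|+\delta^{-C}\|f\|_{H^1}.
\end{equation}
Let $\phi^0$, $p$ and $\bar g_2$ be the harmonic extensions of $v_2$, $v_1$ and $g_2$ to $\{-h<z<0\}$. In the physical variables,
\begin{equation}\label{virial}
\begin{aligned}
\frac12\frac d{dt}\big(\|\omega v_1\|^2&+\|\omega\na\phi^0\|^2\big)+\mathcal D\\
&=2\iint\omega\,p\,\na\omega\cdot\na\phi^0+\int\omega^2v_1g_1+\iint\omega^2\na\phi^0\cdot\na\bar g_2,
\end{aligned}
\end{equation}
where $\mathcal D=\|\sqrt m\,\omega v_1\|^2+\|\sqrt m\,\omega\na\phi^0\|^2$. By \eqref{ell}, $\mathcal D\approx|v|_0^2$.

The flux term requires an almost sharp constant. Let $\varpi^2=m\omega^2/h$ and $\Theta=\frac12\varpi^2(h^2-(z+h)^2)$. Green's formula for $p^2$ and $\Theta$ reads
\[
2\iint\Theta|\na p|^2-\iint p^2\Delta\Theta=\int h\varpi^2v_1^2-\int_{z=-h}p^2\,\p_n\Theta .
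\]
Here $-\Delta\Theta=(1+O(a))\varpi^2$, and $\p_n\Theta=O(\delta)\varpi^2$ on the bottom. The bottom integral is absorbed by the trace inequality in the lower half of the layer. Hence
\[
\iint\frac{m\omega^2}h\,p^2\le(1+Ca)\int m\omega^2v_1^2 .
\]
By \eqref{weights}, the flux term in \eqref{virial} is at most $\beta(1+Ca)\mathcal D$. We have $\beta(1+Ca)<1$ when $a$ is small.

We integrate \eqref{virial} in time and use \eqref{gest} and \eqref{weights}. If $\chi=1$ on $[-R,R]$, we obtain
\[
\cN_0\lesssim(\gamma^{-1}+e^{-aR})\,\cN_2+C_R\|e^{-\sigma t}\chi v\|_{L^2H^2}+\delta^{-C}\|f\|_{L^2H^1}.
\]
By Proposition \ref{prop-high} with $s=3$ and by \eqref{hardy}, we may replace the left-hand side by $\cN_3+\cN_*$, if we measure $f$ in $L^2H^4$. The first term on the right is then absorbed for $R$ and $\gamma_0$ large. Finally $\|e^{-\sigma t}\chi v\|_{L^2H^3}\le C_R(\cN_3+\cN_*)$, and we conclude by interpolating $H^2$ between $H^3$ and $H^{-k}$. \qed

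\subsection{A resolvent bound for the line waves}
The same estimates turn (S1) into a uniform bound. Let $H^s_{a,\eta}$ denote the norm $\|\langle D_\xi,\eta\rangle^s(e^{a\xi}v)\|_{L^2(\R)}$.

\begin{lem}\label{lem-res}
Let $a>0$ be small, $s\ge3$ and $\eta_0>0$. For $\Re\lambda\ge0$ and $|\lambda|+|\eta|\ge\eta_0$, one has, locally uniformly in $(c,h)$,
\[
\|(\lambda-L(\eta))^{-1}g\|_{H^s_{a,\eta}}\le C\|g\|_{H^{s+1}_{a,\eta}} .
\]
\end{lem}

\begin{proof}
For large $\Re\lambda$, this is the standard energy estimate. For bounded $\sigma=\Re\lambda$, we repeat the two proofs above for the exact line wave, with $\delta=0$, $x=\xi/c$ and $\omega=e^{a\xi-\sigma t}$. We apply them to $e^{\lambda t+i\eta y}v(\xi)$, where $y$ is the transverse variable and $(\lambda-L(\eta))v=g$. The weighted densities do not depend on $(t,y)$, so we do not integrate in these variables. Now $m$ is a positive constant, no condition on $\gamma$ arises, the source is measured with the weight $\omega$, and \eqref{hardy} is replaced by $a\|e^{a\xi}v_2\|\le\|e^{a\xi}\p_\xi v_2\|$. We obtain
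\[
\|v\|_{H^s_{a,\eta}}\lesssim\|g\|_{H^{s+1}_{a,\eta}}+\|v\|_{L^2(|\xi|\le R)} .
\]
The last term is absorbed if $|\eta|$ is large. It is also absorbed if $|\lambda|$ is large, since $\lambda v=g+L(\eta)v$. The remaining parameters form a compact set. If the bound failed there, a normalized sequence would converge weakly to a nonzero element of the kernel of some $\lambda-L(\eta)$, contradicting (S1).
\end{proof}

\section{The linearized system near the crest}\label{sec-crest}

In this section $U=U^\app$. Our goal is the following polynomial bound.

\begin{prop}\label{prop-main}
If $\gamma$ is large and $\delta$ is small, the solution of $P_{U^\app}v=f$, $v(0)=0$ satisfies $\cN_0\le\delta^{-C}\|f\|_{L^2H^4}$.
\end{prop}

\subsection{Frozen coefficients}
To work with a differential operator, we keep the potential as an unknown. For $\bv=(v_1,\phi)$, with $\phi$ defined in the fluid domain of $U^\app$ and $v_2=\phi|_{z=\zeta^\app}$, set
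\[
\bP\bv=\begin{pmatrix}\Delta_{X,z}\phi\\(\p_z\phi+\delta\na h\cdot\na_X\phi)|_{z=-h}\\\p_tv_1+\dv(Vv_1)-(\p_z\phi-\na\zeta^\app\cdot\na_X\phi)|_{z=\zeta^\app}\\\p_tv_2+V\cdot\na v_2+\fa v_1\end{pmatrix}.
\]
Up to $O(\delta^\infty)$, this is the linearization of \eqref{euler}, with $\phi$ the variation of $\Phi$ at fixed $z$.

Let $\theta:\cO\to\R/\mathbb Z$ label the rays, that is, the integral curves of $\bn$. Let $\mathsf Y$ be the inverse of the map $(\tau,\theta)$, and put $y=\theta(\delta X)/\delta\in\R/\delta^{-1}\mathbb Z$. On $\{|x|\le R_\delta\}$ we use the coordinates $(t,x,y,\rho)$, in which
\[
\p_t\ \text{becomes}\ \p_t-\p_x,\qquad\na_X=\na\tau\,\p_x+\na\theta\,\p_y,\qquad Y=\mathsf Y(\delta t+\delta x,\delta y).
\]
For fixed $Y\in\cO$, let $\bP_Y$ be the operator obtained from $\bU_0(\cdot,Y)$ with $\delta=0$. It is the linearization about a line solitary wave. When $\phi$ is the harmonic extension of $v_2$, we have $\bP_Y\bv=(0,0,(\p_t-L_Y(D_y))v)$, where $L_Y(\eta)$ is $L(|\na\theta|\eta)$ written in the variable $x$. Put $Y_0(t,y)=\mathsf Y(\delta t,\delta y)$. Proposition \ref{prop-app} gives:
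\begin{itemize}
\item[(P1)] The coefficients of $\bP$ and $\bP_{Y_0}$ differ by $O(\delta\langle x\rangle)$, and those of $\p_t$ coincide.
\end{itemize}

Let $\sum\delta^j\mathbf D_j$ be the expansion of $(\p_t\zeta^\app,\p_t\Phi^\app)$, the derivatives being taken at fixed $(X,z)$. Differentiating Proposition \ref{prop-app}(i) in time shows that $\bP$ annihilates this series. The term $\mathbf D_0$ decays at both ends and corresponds to the kernel of $L_Y(0)$. The polynomial part of $\mathbf D_1$ is $(0,-\kappa(Y))$. Define
\[
\bZ=\mathbf D_0+\delta\big(\mathbf D_1+(0,\kappa(Y))\big).
\]
Both terms decay exponentially as $x\to-\infty$. Since $\bP(0,\kappa(\delta X))=O(\delta)$, the terms of order $1$ and $\delta$ in $\bP\bZ$ vanish. Every term of the Taylor remainder contains a derivative of one of the two terms of $\bZ$, and so has the same decay.

We need the backward problem, so we make the change $(t,x,\phi)\mapsto(T/\delta-t,-x,-\phi)$. Up to the signs of its components, $\bP$ becomes the linearization about the reversed flow. Since the solitary waves are symmetric, the frozen operators keep their form, and (P1) remains true. We keep the same notation for the reversed objects. The property of $\bZ$ now reads:
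\begin{itemize}
\item[(P2)] Let $\mathsf w=\langle x\rangle^C\min(1,e^{-2ax})$. Then, with all derivatives,
\[
\bZ=\be_1(Y_0)+O(\delta\mathsf w),\qquad\bP\bZ=O(\delta^2\mathsf w),
\]
where $e_1(Y)$ spans $\ker L_Y(0)$ and $\be_1$ is its harmonic extension.
\end{itemize}

Let $\|\cdot\|_{(a)}$ be the space-time $L^2$ norm with weight $e^{ax-\sigma t}$.

\begin{lem}\label{lem-quasi}
There is an integer $k$ with the following property. Let $R,\varepsilon>0$, let $\gamma$ be large and $\delta$ small. For every smooth $g$ supported in $|x|\le R$ with $\|e^{-\sigma t}g\|_{L^2H^k}\le1$, there is $\bv$, supported in $|x|\le R_\delta$ and vanishing at $t=0$, such that the reversed operator satisfies
\[
\|\bP\bv-(0,0,g)\|_{(a)}\le\varepsilon,\qquad\|(v_1,v_2)\|_{(a)}\le\delta^{-3}.
\]
\end{lem}

We first show that this lemma implies the proposition.

\subsection{Proof of Proposition \ref{prop-main}}
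We return to the original direction of time. Let $\chi$ be given by Proposition \ref{prop-far}, and let $g=\chi g'$ with $g'$ smooth and $\|e^{\sigma t}g'\|_{L^2H^k}\le1$. Lemma \ref{lem-quasi} provides $\tilde\bv$, vanishing at $t=T/\delta$, such that $\bP\tilde\bv=(0,0,g)+\bF$. With the weight $e^{-ax+\sigma t}$, the norm of $\bF$ is $O(\varepsilon)$ and that of $(\tilde v_1,\tilde v_2)$ is $O(\delta^{-3})$. By Green's formula,
\begin{align*}
\frac d{dt}\int(v_1\tilde v_2-v_2\tilde v_1)={}&\int(v_1g_2-v_2g_1)+\int(f_1\tilde v_2-f_2\tilde v_1)\\
&+\int(v_1F_4-v_2F_3)-\int\phi|_{z=-h}\,F_2-\iint\phi\,F_1 .
\end{align*}
The time integral of the left-hand side is zero. On $\{|x|\le R_\delta\}$ we have $\sqrt m\,\omega\approx e^{ax-\sigma t}$ and $|\phi|\le|v_2|+\int|\p_\rho\phi|\,d\rho$. The time integral of the second line is thus $O(\varepsilon)(\cN_0+\cN_*)$. Taking the supremum over $g'$, we obtain
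\[
\|e^{-\sigma t}\chi v\|_{L^2H^{-k}}\lesssim\varepsilon(\cN_0+\cN_*)+\delta^{-C}\|f\|_{L^2L^2}.
\]
The constant $C_k$ in Proposition \ref{prop-far} does not depend on $\gamma$. It therefore suffices to choose $\varepsilon$ small, then $\gamma$ large, and then $\delta$ small. \qed

\subsection{Proof of Lemma \ref{lem-quasi}}
We estimate the frozen problems with the stronger weight $e^{ax+a|x|/2}\approx e^{ax/2}+e^{3ax/2}$, which absorbs the powers of $\langle x\rangle$ in (P1). The resolvents for the two exponents agree on the intersection of the two spaces: this holds for large $\Re\lambda$, and then by analytic continuation. Hence (S2) and Lemma \ref{lem-res} hold with this weight.

By (S2) and compactness, there is $\lambda_0>0$ such that, for all $Y\in\cO$ and all small $\eta$, the spectrum of $L_Y(\eta)$ in $\{|\lambda|\le\lambda_0\}$ consists of the two small eigenvalues. Let $\Pi_Y(\eta)$ be the associated Riesz projection. Choose $e_2(Y)$ in the range of $\Pi_Y(0)$, smooth in $Y$, with $L_Y(0)e_2=e_1$. Let $\eta_0>0$ be small, and assume $\delta\le\eta_0$.

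\medskip
\emph{Step 1: the nonresonant part.} Extend $g$ by zero in time and expand it in Fourier series in $y$. For each fixed $Y$, define $\mu_1^Y(t,y)$ and $\mu_2^Y(t,y)$ by
\[
\Pi_Y(\eta)\big(\hat g-\hat\mu_1^Ye_1-\hat\mu_2^Ye_2\big)=0\quad\text{if }|\eta|\le\eta_0,\qquad\hat\mu^Y_1=\hat\mu^Y_2=0\quad\text{if }|\eta|>\eta_0 .
\]
Let $\bv^Y$ be the solution, with zero initial data, of
\[
\bP_Y\bv^Y=\big(0,0,\,g-\mu_1^Ye_1-\mu_2^Ye_2\big).
\]
After a Laplace transform in $t$, the map from $\hat g$ to $\hat v^Y$ is holomorphic and bounded on $\Re\lambda\ge0$, with a fixed loss of derivatives. If $|\eta|>\eta_0$ or $|\lambda|\ge\lambda_0$, this is Lemma \ref{lem-res}. Otherwise the two poles have been removed, and we use the maximum principle in the disc $|\lambda|\le\lambda_0$. By the resolvent identity, the same is true of the derivatives in $Y$. If $k$ is a large enough absolute constant, Plancherel's theorem and \eqref{ell} give
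\begin{equation}\label{reg}
\sup_{Y\in\cO}\ \sum_{|\alpha|\le4}\big\|e^{-\sigma t}(e^{ax/2}+e^{3ax/2})\,\p_Y^\alpha\bv^Y\big\|_{L^2H^3}\le C_{\eta_0}.
\end{equation}

Let $\bv^{\rm reg}$ and $\mu=(\mu_1,\mu_2)$ be the values of $\bv^Y$ and $\mu^Y$ at $Y=Y_0(t,y)$. The embedding $H^2(\cO)\subset L^\infty(\cO)$ shows that this substitution preserves $L^2$ bounds, at the cost of two derivatives in $Y$. Each derivative which falls on $Y_0$ produces a factor $\delta$. By (P1) and \eqref{reg}, on $\{|x|\le R_\delta\}$,
\begin{equation}\label{step1}
\big\|\bP\bv^{\rm reg}-(0,0,g-\mu_1e_1-\mu_2e_2)\big\|_{(a)}\le C_{\eta_0}\delta .
\end{equation}
Write $\|\cdot\|_\sigma$ for the $L^2_{t,y}$ norm with weight $e^{-\sigma t}$. Since $\Pi_Y(\eta)$ is smooth on a fixed interval of $\eta$, we also have
\begin{equation}\label{mu}
\|\p_y^j\mu\|_\sigma\le C_j\,\eta_0^j,
\end{equation}
where $C_j$ does not depend on $\eta_0$.

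\medskip
\emph{Step 2: the equation of the crest.} Let $\bar\lambda(\eta)$ be the mean of the two small eigenvalues, and set
\[
b_2(\eta)=\Pi_Y(\eta)e_2,\qquad b_1(\eta)=(L_Y(\eta)-\bar\lambda)\,b_2(\eta).
\]
These are smooth functions of $(Y,\eta^2)$, and $b_j(0)=e_j$. By (S2) and the Cayley--Hamilton theorem, there are smooth positive functions $\nu(Y)$ and $\varsigma(Y)$ such that
\[
\bar\lambda=-\nu\eta^2+O(\eta^4),\qquad(L_Y(\eta)-\bar\lambda)\,b_1=\big(-\varsigma\eta^2+O(\eta^4)\big)b_2 .
\]
Write $b_j=e_j+\eta^2e_j'+O(\eta^4)$, and let $\be_j+\eta^2\be_j'+O(\eta^4)$ be its harmonic extension at frequency $\eta$. For functions $\vartheta_1,\vartheta_2$ of $(t,y)$, we obtain the identity
\begin{equation}\label{frozen}
\bP_Y\sum_{j=1}^2(\be_j-\be_j'\p_y^2)\vartheta_j=\Big(0,0,\sum_{j=1}^2(e_j-e_j'\p_y^2)\,\mathcal A_j\vartheta\Big)+\sum_{j=1}^2\mathbf r_j\,\p_y^4\vartheta_j ,
\end{equation}
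where the $\mathbf r_j$ are fixed profiles in the weighted space, and
\[
\mathcal A_1\vartheta=\p_t\vartheta_1-\vartheta_2-\nu\p_y^2\vartheta_1,\qquad\mathcal A_2\vartheta=\p_t\vartheta_2-\varsigma\p_y^2\vartheta_1-\nu\p_y^2\vartheta_2 .
\]

We now evaluate $\nu$ and $\varsigma$ at $Y_0(t,y)$, and solve the parabolic system $\mathcal A_j\vartheta=\mu_j$ with zero initial data. Let $w=(\p_y\vartheta_1,\vartheta_2)$, $\mu'=(\p_y\mu_1,\mu_2)$ and $W_j=\|\p_y^jw\|_\sigma$. We use the energies $\int\varsigma|\p_y^jw_1|^2+|\p_y^jw_2|^2\,dy$. A derivative of order $l$ of a coefficient is $O(\delta^l)$, and the terms $O(\delta)W_j^2$ are absorbed by $\sigma W_j^2$ when $\gamma$ is large. Hence
\[
\sigma W_0^2+W_1^2\lesssim\|\mu'\|_\sigma W_0,\qquad
\sigma W_j^2+W_{j+1}^2\lesssim\|\p_y^{j-1}\mu'\|_\sigma^2+\delta^3\sum_{1\le i<j}W_i^2\quad(1\le j\le3).
\]
We combine this with \eqref{mu}, with the equation for $\vartheta_1$, and with $\sigma\|\vartheta_1\|_\sigma\le\|\p_t\vartheta_1\|_\sigma$. This gives
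\begin{equation}\label{crest}
\sigma^2\|\vartheta_1\|_\sigma+\sigma\|\p_t\vartheta_1\|_\sigma+\sigma W_0+\sqrt\sigma\,W_1+W_2\lesssim1,\qquad W_3+W_4\lesssim\eta_0 ,
\end{equation}
with constants independent of $\eta_0$, $\gamma$ and $\delta$.

\medskip
\emph{Step 3: the resonant part.} With the profiles evaluated at $Y_0$, let
\[
\bv^{\rm res}=\vartheta_1\bZ+\vartheta_2\,\be_2-\p_y^2\vartheta_1\,\be_1'-\p_y^2\vartheta_2\,\be_2' .
\]
By (P1) and (P2),
\[
\bP(\vartheta_1\bZ)=\big(\bP_Y(\vartheta_1\be_1)\big)\big|_{Y=Y_0}+O(\delta^2\mathsf w)\,\vartheta_1+O(\delta\mathsf w)\,(\p_t\vartheta_1,\p_y\vartheta_1,\p_y^2\vartheta_1).
\]
The other three terms of $\bv^{\rm res}$ involve only $w$ and its derivatives, and for them freezing the coefficients costs $O(\delta)\sum_{j\le4}W_j$. The same is true of the commutator of $\p_y^2$ with $\mathcal A_j$. It follows from \eqref{mu}, \eqref{frozen} and \eqref{crest} that, on $\{|x|\le R_\delta\}$,
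\begin{align*}
\big\|\bP\bv^{\rm res}-(0,0,\mu_1e_1+\mu_2e_2)\big\|_{(a)}
&\lesssim\delta^2\|\vartheta_1\|_\sigma+\delta\|\p_t\vartheta_1\|_\sigma+\delta\sum_{j\le4}W_j+W_3+W_4+\|\p_y^2\mu\|_\sigma\\
&\lesssim\gamma^{-1}+\eta_0 .
\end{align*}

Finally, let $\bv$ be the product of $\bv^{\rm reg}+\bv^{\rm res}$ with a cutoff supported in $|x|\le R_\delta$ and equal to one for $|x|\le R_\delta-1$. With the weight $e^{ax+a|x|/2-\sigma t}$, the sum, its first spatial derivatives and its traces are bounded by $C_{\eta_0}\delta^{-2}$. This gives the second estimate of the lemma. Since $e^{-aR_\delta/2}=\delta^3$, it also shows that the cutoff creates an error $C_{\eta_0}\delta$. Together with \eqref{step1}, the total error is at most $C(\gamma^{-1}+\eta_0)+C_{\eta_0}\delta$. We choose $\eta_0$ small, $\gamma$ large and then $\delta$ small. \qed

\section{Proof of Theorem \ref{thm}}\label{sec-proof}

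It remains to prove part (2). Let $\cG(u)=\cW(U^\app+u)$, and let $\Psi(u)F$ be the solution of $d\cG(u)\dot U=F$, $\dot U(0)=0$.

\begin{prop}\label{prop-tame}
There is an integer $r$ with the following property. For every $\bar s$ there is $M$ such that, if $\delta$ is small and $\|u\|_r\le\delta^M$, then
\[
\|\Psi(u)F\|_s\le\delta^{-M}\big([F]_{s+r}+\|u\|_{s+r}[F]_r\big),\qquad0\le s\le\bar s .
\]
\end{prop}

\begin{proof}
Fix $\gamma$ large, depending on $\bar s$. Let $P_Uv=f$, $v(0)=0$. The weights lie between two powers of $\delta$, and $v_2$ is the time integral of $f_2-V\cdot\na v_2-\fa v_1$. Hence, for $s\ge1$,
\[
\|v\|_{L^2H^s}\le\delta^{-C}\big(\cN_s+\|f\|_{L^2L^2}\big).
\]
By \eqref{ell}, the norms $\cN_0$ associated with $U$ and with $U^\app$ are equivalent. We apply Proposition \ref{prop-main} to the equation $P_{U^\app}v=f+(P_{U^\app}-P_U)v$, and then Proposition \ref{prop-high} with $s=5$. After enlarging $r$, we get
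\[
\cN_0\le\delta^{-C}\big(\|f\|_{L^2H^4}+\|u\|_r\|v\|_{L^2H^5}\big)\le\delta^{-C'}\big(\|f\|_{L^2H^6}+\|u\|_r\,\cN_0\big).
\]
The last term is absorbed if $M$ is large. Proposition \ref{prop-high} now yields, for $s$ in any fixed finite range,
\[
\|v\|_{L^2H^s}\le\delta^{-C}\big(\|f\|_{L^2H^{s+6}}+\|u\|_{s+r}\|f\|_{L^2H^6}\big).
\]
The equation and \eqref{tame} then bound $v$, $\p_tv$ and $\p_t^2v$ uniformly in time, with a fixed further loss of derivatives. We return to $\dot U$ by \eqref{lin}.
\end{proof}

We enlarge $r$ so that $r\ge k$ and so that, for $\|u\|_{2r}$ small,
\begin{equation}\label{G}
[\cG(u)]_s\lesssim1+\|u\|_{s+r},\qquad[d\cG(u)v]_r\lesssim\|v\|_{2r},\qquad[d^2\cG(u)(v,v)]_r\lesssim\|v\|_{2r}^2 .
\end{equation}
Let $\bar s=18r+9$ and $s_*=\bar s+2r$, and let $M$ be given by Proposition \ref{prop-tame}. Put $\Lambda_0=\delta^{-M-N-1}$ and $\Lambda_{j+1}=\Lambda_j^{3/2}$. Let $J_j$ be the truncation to frequencies at most $\Lambda_j$ in $X$. Starting from the time-independent function $u_0=U_{\rm in}-U^\app(0)$, define
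\[
v_j=-\Psi(u_j)\cG(u_j),\qquad u_{j+1}=u_j+J_jv_j .
\]
All the $u_j$ have the same initial value. We prove by induction that
\begin{equation}\label{ind}
[\cG(u_j)]_r\le\Lambda_j^{-8r-4},\qquad\|u_j\|_{s_*}\le\Lambda_j^{4r+2},\qquad\|u_j\|_{2r}\le\Lambda_0^{-1}.
\end{equation}
Since $\cG(0)=O(\delta^\infty)$, this holds for $j=0$, and $\|u_0\|_{2r}\le\Lambda_0^{-2}$, if $M_*$ is large and $\delta$ is small.

Assume \eqref{ind} up to the index $j$. Since $\delta^{-M}\le\delta\Lambda_j$, Proposition \ref{prop-tame} and \eqref{G} give $\|v_j\|_0\lesssim\delta\Lambda_j^{-8r-3}$ and $\|v_j\|_{\bar s}\lesssim\delta\Lambda_j^{4r+3}$. Therefore
\[
\|J_jv_j\|_{2r}\lesssim\delta\Lambda_j^{-6r-3},\qquad\|J_jv_j\|_{s_*}\lesssim\delta\Lambda_j^{6r+3},\qquad\|(1-J_j)v_j\|_{2r}\lesssim\delta\Lambda_j^{-12r-6}.
\]
The first bound, summed over the indices up to $j$, gives the third inequality in \eqref{ind} for $j+1$. The second bound gives the second inequality. By Taylor's formula,
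\[
[\cG(u_{j+1})]_r\lesssim\|(1-J_j)v_j\|_{2r}+\|J_jv_j\|_{2r}^2\lesssim\delta\Lambda_{j+1}^{-8r-4},
\]
which gives the first one.

The sequence $u_j$ thus converges in the norm $\|\cdot\|_{2r}$. Its limit $u$ satisfies $\cG(u)=0$, $u(0)=u_0$ and $\|u\|_{2r}\le\delta^N$. By uniqueness \cite{Lannes}, $U^\app+u$ is the solution of \eqref{ww} with data $U_{\rm in}$. \qed

\appendix

\section{Small solitary waves -- proof of Proposition \ref{prop-small}}\label{app}

By scaling we take $h=1$, and we set $\epsilon^2=1-c^{-2}$. We use the following results, which hold for small $\epsilon$ and $a=\epsilon/4$.

\begin{itemize}
\item[(a)] \cite[Theorems 3.1 and 5.1]{PS}; see also \cite{Beale}. There is a smooth family of even solitary waves, close to $\epsilon^2\sech^2(\sqrt3\epsilon\xi/2)$ and decaying faster than $e^{-\epsilon|\xi|}$. The only point of the spectrum of $L(0)$ in $\Re\lambda\ge0$ is the isolated eigenvalue $0$. It has algebraic multiplicity two, and the derivatives of the wave in $\xi$ and $c$ form a Jordan chain.

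\item[(b)] \cite[Theorems 1.2 and 1.4, Lemma 2.1]{RS}. There is $\eta_1>0$ such that, for $0<|\eta|\le\eta_1$, the operator $L(\eta)$ has two eigenvalues with negative real part and with the expansion in (S2). The associated projection is continuous in $\eta\in[-\eta_1,\eta_1]$. Let $\mathbb Q$ be the projection which removes these modes from a function of $(\xi,y)$. Then $\lambda-L(D_y)$ has a bounded inverse on the range of $\mathbb Q$, in the weighted energy space, whenever $\Re\lambda\ge0$.

\item[(c)] \cite[Appendix B]{RS}, following \cite{PS}. For $0<a'\le\epsilon/4$, the symbol on $\mathcal Y_{a'}$ of the operator $L^0(\eta)$ associated with still water has eigenvalues of real part at most $-a'(c-1/\cos a')<0$.
\end{itemize}

Smoothness and decay of all derivatives follow from (a) by elliptic regularity. The inequalities $V<c$ and $\fa>0$ hold because the waves are small.

Let $\Re\lambda\ge0$ and $0<a'\le\epsilon/4$. The operator $\lambda-L(\eta)$ is elliptic on $\mathcal Y_{a'}$, and by (c) its limit as $|\xi|\to\infty$ is invertible. It is therefore Fredholm. Its index is zero, since it is invertible for large $\lambda$. So its spectrum in $\Re\lambda\ge0$ consists of isolated eigenvalues.

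Suppose that $v\in\mathcal Y_a$ is an eigenfunction of $L(\eta_*)$ with $\eta_*\ne0$ and $\Re\lambda\ge0$. If $|\eta_*|\le\eta_1$, it is annihilated by the projection in (b), which corresponds to other eigenvalues. Let $\chi_n(y)$ have unit $L^2$ norm and Fourier support shrinking to $\eta_*$. Then $\mathbb Q(v\chi_n)$ has norm bounded below, while its image under $\lambda-L(D_y)$ tends to zero. This contradicts (b). Together with (a), this proves (S1) and (S2) for $a=\epsilon/4$.

Next, the generalized eigenfunctions with $\Re\lambda\ge0$ do not depend on $a'\in(0,\epsilon/4]$. Indeed, they are smooth. By the decay of the wave and \eqref{ell}, $L(\eta)-L^0(\eta)$ maps the smooth elements of one of these spaces into each of the others. By (c) and a shift of contour, the inverses of $\lambda-L^0(\eta)$ agree on the intersections. The same argument applies for $\lambda$ near $0$. Thus (S1) and (S2) hold for all such $a'$.

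Finally, the range of $L(0)$ has codimension one, and it is annihilated by the symplectic product with the translation mode. Since the Jordan chain has length exactly two, this product does not vanish on the $c$-derivative of the wave. By the profile equations,
\[
\p_cE=c\int\big(\p_\xi\psi\,\p_c\zeta-\p_\xi\zeta\,\p_c\psi\big)\,d\xi\ne0 .
\]
Since $E>0$ and $E\to0$ as $c\to1$, we conclude that $\p_cE>0$. \qed

\begin{thebibliography}{99}
\bibitem{ASL} B. Alvarez-Samaniego and D. Lannes, Large time existence for 3D water-waves and asymptotics, \emph{Invent. Math.} 171 (2008).
\bibitem{Beale} J. T. Beale, The existence of solitary water waves, \emph{Comm. Pure Appl. Math.} 30 (1977).
\bibitem{Boussinesq} J. Boussinesq, Th\'eorie des ondes et des remous qui se propagent le long d'un canal rectangulaire horizontal, \emph{J. Math. Pures Appl.} 17 (1872).
\bibitem{Craig} W. Craig, An existence theory for water waves and the Boussinesq and Korteweg--de Vries scaling limits, \emph{Comm. Partial Differential Equations} 10 (1985).
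\bibitem{DS} S. I. Dejak and I. M. Sigal, Long-time dynamics of KdV solitary waves over a variable bottom, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem{dLGMMP} A. de Laire, O. Goubet, M. E. Mart\'inez, C. Mu\~noz and F. Poblete, Dynamics of generalized abcd Boussinesq solitary waves under a slowly variable bottom, arXiv:2511.21632.
\bibitem{dPJM} M. del Pino, R. L. Jerrard and M. Musso, Interface dynamics in semilinear wave equations, \emph{Comm. Math. Phys.} 373 (2020).
\bibitem{FM} T. Fradin and B. Melinand, Large-time existence for the gravity water waves equations, arXiv:2611.32994.
\bibitem{GX} J. Goodman and Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, \emph{Arch. Rational Mech. Anal.} 121 (1992).
\bibitem{GR} E. Grenier and F. Rousset, Stability of one-dimensional boundary layers by using Green's functions, \emph{Comm. Pure Appl. Math.} 54 (2001).
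\bibitem{Grimshaw} R. Grimshaw, The solitary wave in water of variable depth, \emph{J. Fluid Mech.} 42 (1970); Part 2, \emph{ibid.} 46 (1971).
\bibitem{GMWZ} O. Gu\`es, G. M\'etivier, M. Williams and K. Zumbrun, Existence and stability of multidimensional shock fronts in the vanishing viscosity limit, \emph{Arch. Ration. Mech. Anal.} 175 (2005).
\bibitem{Holmer} J. Holmer, Dynamics of KdV solitons in the presence of a slowly varying potential, \emph{Int. Math. Res. Not.} (2011).
\bibitem{HPS} J. Hornick, D. E. Pelinovsky and G. Schneider, On the long-wave approximation of solitary waves in cylindrical coordinates, arXiv:2409.02793.
\bibitem{Jerrard} R. L. Jerrard, Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space, \emph{Anal. PDE} 4 (2011).
\bibitem{KT} T. Kataoka and M. Tsutahara, Transverse instability of surface solitary waves, \emph{J. Fluid Mech.} 512 (2004).
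\bibitem{KR} A. G. Kulikovskii and V. A. Reutov, Movement of solitary and periodic waves with an amplitude close to the limiting in a liquid layer of slowly varying depth, \emph{Fluid Dynamics} 11 (1976).
\bibitem{Lannes} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005).
\bibitem{LS} D. Lannes and J.-C. Saut, Weakly transverse Boussinesq systems and the Kadomtsev--Petviashvili approximation, \emph{Nonlinearity} 19 (2006).
\bibitem{Miles77} J. W. Miles, Diffraction of solitary waves, \emph{Z. Angew. Math. Phys.} 28 (1977).
\bibitem{Miles79} J. W. Miles, On the Korteweg--de Vries equation for a gradually varying channel, \emph{J. Fluid Mech.} 91 (1979).
\bibitem{Miz} T. Mizumachi, Stability of line solitons for the KP-II equation in $\R^2$, \emph{Mem. Amer. Math. Soc.} 238 (2015).
\bibitem{Moser} J. Moser, A new technique for the construction of solutions of nonlinear differential equations, \emph{Proc. Nat. Acad. Sci. USA} 47 (1961).
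\bibitem{Munoz} C. Mu\~noz, On the soliton dynamics under slowly varying medium for generalized Korteweg--de Vries equations, \emph{Anal. PDE} 4 (2011).
\bibitem{OS} L. A. Ostrovsky and V. I. Shrira, Instability and self-refraction of solitons, \emph{Sov. Phys. JETP} 44 (1976).
\bibitem{PS} R. L. Pego and S.-M. Sun, Asymptotic linear stability of solitary water waves, \emph{Arch. Ration. Mech. Anal.} 222 (2016); numbering as in arXiv:1009.0494.
\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, \emph{Comm. Math. Phys.} 164 (1994).
\bibitem{RS} F. Rousset and C. Sun, Transverse linear stability of one-dimensional solitary gravity water waves, arXiv:2402.11115.
\bibitem{SW} G. Schneider and C. E. Wayne, The long-wave limit for the water wave problem. I, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{TZ} B. Texier and K. Zumbrun, Nash--Moser iteration and singular perturbations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).
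\bibitem{WH} J. Wang and M. A. Hoefer, Modulation theory of Y- and X-wave Kadomtsev--Petviashvili solitons, arXiv:2610.31425.
\bibitem{Wang} X. Wang, Global solution for the 3D gravity water waves system above a flat bottom, \emph{Adv. Math.} 346 (2019).
\bibitem{Whitham} G. B. Whitham, A new approach to problems of shock dynamics. Part I, \emph{J. Fluid Mech.} 2 (1957).
\bibitem{Wu} S. Wu, Well-posedness in Sobolev spaces of the full water wave problem in 3-D, \emph{J. Amer. Math. Soc.} 12 (1999).
\end{thebibliography}

\end{document}
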